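\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{teo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FIT}{\mathrm{FIT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spn}{\operatorname{span}}

\title[Whitney Extension for Hypersurfaces]{Computability and Complexity of Whitney Extension for Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 58C25; Secondary 03D35, 65D17, 68Q17}
\keywords{Whitney Extension Theorems; manifold fitting; hardness of approximation}

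\begin{document}

\begin{abstract}
We determine the dimensions in which one can efficiently estimate the regularity of the best closed $C^m$ hypersurface through a given finite set $E\subseteq\RR^n$. No density assumption is made on $E$.
For $N$ points in $\RR^2$ or $\RR^3$, with $O(N\log N)$ operations we either find a hypersurface that has a prescribed regularity up to a constant factor, or certify that none has that regularity.
In $\RR^4$ the best regularity can be approximated within a constant factor in polynomial time.
For every $n\ge5$, approximating it within any constant factor is NP-hard.
For $n\ge12$ it is undecidable whether a compact semialgebraic set lies on a closed smooth hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the computational content of the geometric form of Whitney Extension, where one looks for a hypersurface through a given set instead of a function with given values.
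For functions, there are positive answers in both of the usual models of computation.
Brun, Gherardi and Marcone \cite{BGM} proved that the extension of jets in Whitney's theorem \cite{W34} is computable in the Type-2 sense.
In the real RAM model, Fefferman and Klartag \cite{FK1,FK2} compute an interpolant of $N$ values, whose $C^m$ norm is least possible up to a constant factor, with $O(N\log N)$ operations in every dimension.
We show that for hypersurfaces the answer depends on the dimension, and we locate the threshold.\smallskip

An instance of our problem is a set $E\subseteq\RR^n$, and a solution is a compact $C^m$ hypersurface without boundary that contains $E$.
The role of the norm is played by the largest scale at which the hypersurface is locally a graph with controlled derivatives (Definition \ref{Def_Regular}).
For $m=2$ this scale is comparable to the reach.
We write $\tau(E)$ for its supremum over all solutions.

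Several forms of this problem have been studied.
O'Neill \cite{ON} characterizes the compact subsets of $C^m$ manifolds with boundary by a Glaeser refinement together with a topological condition, the existence of a continuous choice of tangent planes.
The efficient reconstruction methods of Amenta and Bern \cite{AB} and of Fefferman, Ivanov, Kurylev, Lassas and Narayanan \cite{FIKLN} assume that the data are dense in the manifold.
Fefferman, Mitter and Narayanan \cite{FMN} allow arbitrary data and an error in mean square, but their running time is exponential in the volume of the manifold, measured in units of its reach.
Hardness was known for a different question, the reconstruction of the homology of a sampled shape \cite{AL}.
To our knowledge, for arbitrary data neither an efficient algorithm with a constant-factor guarantee nor an obstruction to one was known, even for surfaces in $\RR^3$.\smallskip

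Two features separate hypersurfaces from functions.
First, the data do not specify coordinates in which the solution is a graph.
Second, the problem is not local: in a fine sample of a long M\"obius band in $\RR^3$, every small subset lies on a very regular closed surface, but the whole sample does not.

Our solution has three ingredients:
1) a quantitative transversality argument, which replaces hypersurfaces by functions vanishing on $E$ with large gradient on $E$;
2) the algorithm of Fefferman and Klartag, which finds the gradients available near each point;
3) a combinatorial problem describing how these local choices fit together.
If $q$ independent gradients are available near a point, then $E$ has dimension at most $n-q$ there, and we must choose a point of the sphere $S^{q-1}$ over it.
When $2q>n$ a generic choice works.
For $n\le3$ this leaves only a choice of signs.
For $n=4$ we must also choose a circle-valued map on a surface, which is a network flow problem.
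From $n=5$ on, the circle-valued map is defined on a three-dimensional set, where it can encode arbitrary systems of linear equations in bounded integers.

The main result consists of Theorems \ref{Theorem_Three}, \ref{Theorem_Four} and \ref{Theorem_Hard}.
Together they say that, for every $m\ge2$ and unless $\mathrm P=\mathrm{NP}$, \emph{$\tau(E)$ can be approximated within a constant factor in polynomial time if and only if $n\le4$.}
For curves in the plane and surfaces in space the algorithm also produces the hypersurface, and at a given scale it has the same $N\log N$ cost as that of \cite{FK1,FK2}.
Theorem \ref{Theorem_Undecidable} adds that in high dimension the existence of a solution is undecidable.\smallskip

The paper is organized as follows.
Section \ref{Section_Prelim} fixes the problem and the models of computation.
Section \ref{Section_Equations} passes from hypersurfaces to equations, and Section \ref{Section_Local} computes the local information.
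Sections \ref{Section_Three} and \ref{Section_Four} contain the algorithms, and Section \ref{Section_Hard} the negative results.
Section \ref{Section_Open} lists some open questions.
Appendix \ref{Appendix_A} proves Proposition \ref{Prop_Surface}, a technical result used in dimension four.

\section{Hypersurfaces and models of computation}\label{Section_Prelim}

We fix integers $m,n\ge2$ and let $\|\Phi\|=\max_{|\alpha|\le m}\sup_{\RR^n}|\partial^\alpha\Phi|$.
Positive constants $C,c$ depend only on $m$, $n$, the parameters indicated, and constants fixed earlier. They never depend on $E$.

Balls are closed, and $2B$ is the ball concentric with $B$ of twice the radius.
A \emph{bump} for $B$ is a $C^m$ function with values in $[0,1]$, equal to $1$ on $B$ and supported in $2B$.
All bumps are translates and dilates of a fixed piecewise polynomial function.
An \emph{$r$-net} of a set is a maximal subset whose points have mutual distances greater than $r$.

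\begin{defin}[Regular manifold]\label{Def_Regular}
Let $M$ be a compact $C^m$ submanifold of a Euclidean space, without boundary and not necessarily connected.
We call $M$ \emph{$\tau$-regular} if for every $a\in M$ there is a $C^m$ map $h$, from the ball of radius $\tau$ in $T_aM$ to $(T_aM)^\perp$, such that $|D^jh|\le\tau^{1-j}$ for $1\le j\le m$ and $M$ coincides with $a+\operatorname{graph}(h)$ inside $B(a,\tau)$.

A \emph{hypersurface} is such a submanifold of $\RR^n$ of dimension $n-1$.
For nonempty compact $E\subseteq\RR^n$, let $\tau(E)\in[0,\infty]$ be the supremum of the $\tau$ such that $E$ lies on a $\tau$-regular hypersurface.
\end{defin}

\begin{defin}[Fitting problem]
For $\Gamma\ge1$, the problem $\FIT_\Gamma$ has as input a finite set $E\subseteq\QQ^n$.
An algorithm solves it if it accepts when $\tau(E)\ge1$ and rejects when $\tau(E)<1/\Gamma$.
\end{defin}

\begin{remark}
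Solving $\FIT_\Gamma$ for some constant $\Gamma$ is polynomially equivalent to approximating $\tau(E)$ within a constant factor.
Indeed, $\tau(\lambda E)=\lambda\tau(E)$, and $\tau(E)=\infty$ if $E$ lies in a hyperplane.
Otherwise $2^{-Cb}\le\tau(E)\le2^{Cb}$, where $b$ is the length of the input, so we can search among the powers of two.
The lower bound is obtained with small spheres.
The upper bound holds because a $\tau$-regular hypersurface through $E$, with $\tau\ge\diam E$, puts $E$ within $(\diam E)^2/\tau$ of a hyperplane.
\end{remark}

Polynomial time and NP-hardness refer to Turing machines.
When we count \emph{operations} we use the real RAM model of \cite{FK1,FK2}.
In that model, a function is \emph{computed} when we have stored a structure that returns its value and gradient at any given point with $C\log N$ operations, where $N\ge2$ bounds the number of data points.

\begin{teo}[Fefferman--Klartag \cite{FK1,FK2}]\label{Theorem_FK}
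Let $Y\subseteq\RR^n$ have at most $N$ points, and let $f:Y\to\RR$ and $\sigma:Y\to[0,\infty)$.
Let $K^*$ be the infimum of the $K$ for which some $F\in C^m(\RR^n)$ satisfies $\|F\|\le K$ and $|F-f|\le K\sigma$ on $Y$.
With $CN\log N$ operations and $CN$ storage one can compute a number $K$ with $K^*/C\le K\le CK^*$, and a function $F$ with $\|F\|\le CK$ and $|F-f|\le CK\sigma$ on $Y$.
\end{teo}

\section{Equations of hypersurfaces}\label{Section_Equations}

In this section $E\subseteq\RR^n$ is compact and nonempty.
Let $I$ be the space of $\Phi\in C^m(\RR^n)$ with $\|\Phi\|<\infty$ that vanish on $E$.
We will often use that
\begin{equation}\label{Eq_Product}
\nabla(\theta\Phi)=\theta\nabla\Phi\quad\text{on }E,\qquad\text{for }\Phi\in I\text{ and }\theta\in C^m(\RR^n).
\end{equation}

\begin{defin}
An \emph{$L$-equation} for $A\subseteq E$ is a function $\Phi\in I$ with $\|\Phi\|\le L$ and $|\nabla\Phi|\ge1$ on $A$.
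\end{defin}

Notice that an equation for $A$ must vanish on all of $E$.

\begin{lemma}\label{Lemma_Gluing}
Suppose that to every $x\in A\subseteq E$ we attach a unit vector $\nu(x)$ and a function $\Phi_x\in I$ with $\|\Phi_x\|\le L$ and $|\nabla\Phi_x(x)-\nu(x)|\le\frac14$.
Suppose also that $|\nu(x)-\nu(y)|\le\frac14$ whenever $x,y\in A$ and $|x-y|\le r$.
Then $A$ has a $C(L,r)$-equation.
\end{lemma}
\begin{proof}
Let $s=\min(r/2,1/(8nL))$. Let $\{y_j\}$ be an $s$-net of $A$, and $\theta_j$ a bump for $B(y_j,s)$.
The function $\Phi=4\sum_j\theta_j\Phi_{y_j}$ belongs to $I$ and has norm at most $C(L,r)$.
If $x\in A$ and $\theta_j(x)>0$, then $|\nabla\Phi_{y_j}(x)-\nu(x)|\le\frac34$.
Hence (\ref{Eq_Product}) gives $\langle\nabla\Phi(x),\nu(x)\rangle\ge\sum_j\theta_j(x)\ge1$.
\end{proof}

The next lemma is a quantitative transversality statement.
The method of perturbing on one colour class of balls at a time is Donaldson's \cite{Don}.

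\begin{lemma}\label{Lemma_Transversality}
Let $L\ge1$, $0<\delta_0\le1$ and $0\le k\le n$.
Let $Z\subseteq\RR^n$ be covered by finitely many balls $B_j$, such that each $2B_j$ meets at most $L$ of the other doubled balls.
For $z\in Z$ let $\Lambda_z\Phi$ be a vector depending linearly on $(\Phi(z),\nabla\Phi(z))$, with
\[
|\Lambda_z\Phi|\le L\|\Phi\|,\qquad|\Lambda_z\Phi-\Lambda_{z'}\Phi|\le L\|\Phi\|\,|z-z'|\quad(z,z'\in Z\cap B_j).
\]
Assume that for every $j$:
\begin{enumerate}
\item[(a)] for $0<\gamma<1$, the set $Z\cap B_j$ is a union of at most $L\gamma^{-k}$ pieces of diameter at most $\gamma$;
\item[(b)] there are $\Psi_{j,0},\dots,\Psi_{j,k}$, supported in $2B_j$ and of norm at most $L$, with $|\Lambda_z(\sum_it_i\Psi_{j,i})|\ge|t|/L$ for all $z\in Z\cap B_j$ and $t\in\RR^{k+1}$.
\end{enumerate}
If $\|\Phi\|\le L$, there is a linear combination $\Psi$ of the $\Psi_{j,i}$ with $\|\Psi\|\le\delta_0$ and $|\Lambda_z(\Phi+\Psi)|\ge c(L,\delta_0)$ for all $z\in Z$.
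\end{lemma}
\begin{proof}
We first treat one ball. Let $0<\delta\le1$ and $\|\Phi'\|\le L+1$.
We claim that, for a small $\gamma=\gamma(\delta,L)$, some $t\in\gamma\ZZ^{k+1}\cap[-\delta,\delta]^{k+1}$ satisfies
\begin{equation}\label{Eq_OneBall}
\Big|\Lambda_z\Big(\Phi'+\sum_it_i\Psi_{j,i}\Big)\Big|\ge\gamma\quad\text{for all }z\in Z\cap B_j.
\end{equation}
Fix a piece as in (a) and a point $z_0$ in it.
If the inequality fails for $t$ somewhere on the piece, then its left side is at most $C(L)\gamma$ at $z_0$.
By (b), any two such $t$ are within $C(L)\gamma$ of each other, so the piece excludes at most $C(L)$ values of $t$.
In total at most $C(L)\gamma^{-k}$ values are excluded, out of at least $(\delta/\gamma)^{k+1}$. This proves the claim.

Now colour the balls with at most $L+1$ colours, so that doubled balls of the same colour are disjoint.
Apply the claim to all balls of the first colour at once, then to those of the second colour, and so on.
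At each stage choose $\delta$ so small that the corrections have total norm at most $\delta_0$ and each earlier bound (\ref{Eq_OneBall}) is reduced by at most one half in total.
These choices depend only on $L$ and $\delta_0$.
\end{proof}

\begin{prop}\label{Prop_Equations}
\begin{enumerate}
\item If $\tau(E)\ge\tau_0>0$, then $E$ has a $C(\tau_0)$-equation.
\item If $E$ has an $L$-equation, then $E$ lies on a $c(L)$-regular hypersurface. This hypersurface is the zero set of a function equal to $1$ outside a bounded set.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $M\supseteq E$ be $\frac{\tau_0}2$-regular.
By the Jordan--Brouwer theorem $M$ has a continuous unit normal $\nu$.
For $a\in E$, write $M$ near $a$ as the graph of a real function $h$ in the direction $\nu(a)$, and let $P$ be the orthogonal projection onto $T_aM$.
Let $\Phi_a$ be the product of $\langle y-a,\nu(a)\rangle-h(P(y-a))$ and a bump for $B(a,\tau_0/8)$.
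Then $\Phi_a\in I$, $\|\Phi_a\|\le C(\tau_0)$ and $\nabla\Phi_a(a)=\nu(a)$.
Every point of $M\cap B(a,r)$, for $r=c\tau_0$, is joined to $a$ by a short path in the graph, along which $\nu$ changes by at most $\frac14$.
So Lemma \ref{Lemma_Gluing} applies.

(2) Let $\Phi$ be an $L$-equation, let $r=1/(20nL)$, and let $Y$ be an $r$-net of $E$.
Then $|\nabla\Phi|\ge\frac12$ within $10r$ of $Y$.
With bumps $\theta_y$ for $B(y,10r)$, put
\[
\chi=1-\prod_{y\in Y}(1-\theta_y),\qquad\Phi_1=\chi\Phi+1-\chi.
\]
Let $B_j$ be the balls of radius $r$ centred at the points $x_j\in\frac rn\ZZ^n$ with $5r\le\dist(x_j,Y)\le21r$, and let $Z$ be their union.
The doubled balls avoid $E$.
Outside $Z$ we have either $|\nabla\Phi_1|\ge\frac12$ or $\Phi_1=1$.

Apply Lemma \ref{Lemma_Transversality} to $\Phi_1$, with $\Lambda_z\Phi=(\Phi(z),\nabla\Phi(z))$, $k=n$ and $\delta_0=1/(4n)$.
For the $\Psi_{j,i}$ take a bump for $B_j$ multiplied by $1$ and by the coordinates of $x-x_j$.
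We obtain $\Phi_2\in I$, equal to $1$ outside a bounded set, with $\|\Phi_2\|\le C(L)$ and $|\Phi_2|+|\nabla\Phi_2|\ge c(L)$ everywhere.
By the implicit function theorem its zero set is $c(L)$-regular.
\end{proof}

\begin{remark}\label{Remark_Cost}
Let $E$ have $N$ points, and let all parameters be constants.
The families of balls used in Lemma \ref{Lemma_Gluing} and Proposition \ref{Prop_Equations}(2) have $O(N)$ members, each meeting $O(1)$ others.
After sorting the cubes of a fixed grid that contain points of $E$, we obtain nets, neighbours and colourings greedily with $O(N\log N)$ operations.
We can then find the balls containing a given point with $O(\log N)$ operations.

In Lemma \ref{Lemma_Transversality} we try the boundedly many values of $t$ for each ball.
If $Z\subseteq E$ we test (\ref{Eq_OneBall}) at all points of $Z\cap B_j$.
If $Z$ is the union of the balls we test it on a fine grid, losing a factor $2$ in $\gamma$.
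Hence, starting from computed functions, these constructions yield computed functions with $O(N\log N)$ operations and $O(N)$ further storage.
\end{remark}

\section{Available gradients}\label{Section_Local}

From now until the end of Section \ref{Section_Four}, $E$ has $N$ points and $n\le4$.
By Proposition \ref{Prop_Equations} we can fix $L_0$ such that $E$ has an $L_0$-equation whenever $\tau(E)\ge1$.

\begin{lemma}\label{Lemma_Lists}
There is a constant $C_1$ with the following property.
For $0<\eta<1$ and $x\in E$ we can compute a list of at most $C(\eta)$ functions in $I$, of norm at most $C_1$, such that for every $\Phi\in I$ with $\|\Phi\|\le1$ some $\Psi$ in the list has $|\nabla\Psi(x)-\nabla\Phi(x)|\le\eta$.

Given $E\cap B(x,2)$, with at most $N_x\ge2$ points, this takes $C(\eta)N_x\log N_x$ operations and $C(\eta)N_x$ storage.
For rational data, the gradients at $x$ of such a list can be found in polynomial time.
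\end{lemma}
\begin{proof}
Let $t$ be a small multiple of $\eta$.
Choose $t_l\in[t,2t]$ with $x+t_le_l\notin E$, where $e_1,\dots,e_n$ is the standard basis.
For each $v\in t\ZZ^n\cap[-2,2]^n$ apply Theorem \ref{Theorem_FK} to the following data: $f=\sigma=0$ on $E\cap B(x,2)$, and $f=t_lv_l$, $\sigma=t^2$ at $x+t_le_l$.

If $\Phi\in I$, $\|\Phi\|\le1$ and $|\nabla\Phi(x)-v|_\infty\le t$, then Taylor's theorem gives $K^*\le4$, so the number $K$ returned is at most a fixed constant.
We keep the function $F$ whenever $K$ is at most this constant.
Taylor's theorem then gives $|\nabla F(x)-v|\le Ct$.
The list consists of the products of these $F$ with a bump for $B(x,1)$.

For rational data we instead use linear programming to look for polynomials $P_y$ of degree at most $m$, for $y\in E\cap B(x,2)$, with $P_y(y)=0$, $|\nabla P_x(x)-v|_\infty\le t$, and
\[
|\partial^\alpha P_y(y)|\le C,\qquad|\partial^\alpha(P_y-P_z)(y)|\le C|y-z|_\infty^{m-|\alpha|}\qquad(|\alpha|\le m,\ y\ne z).
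\]
The Taylor polynomials of a function $\Phi$ as above solve this system.
By Whitney's theorem \cite{W34}, every solution consists of the Taylor polynomials of a function of norm at most $C$.
\end{proof}

We now fix positive rational constants
\[
1\gg\varepsilon\gg\kappa\gg\kappa'\gg\mu\gg\eta\gg\rho,
\]
each sufficiently small in terms of $m$, $n$ and the preceding ones.
We write $X\approx Y$ when $|X-Y|$ is at most a numerical constant times $\varepsilon$.

Let $\{x_i\}$ be a $\rho$-net of $E$.
We call its indices \emph{vertices}, and say that $i,j$ are \emph{adjacent} if $|x_i-x_j|\le10\rho$.
Each point of $E$ lies in boundedly many balls $B(x_i,2)$.
So the lists of Lemma \ref{Lemma_Lists} for all vertices cost $O(N\log N)$ operations and $O(N)$ storage.

From the list at $x_i$ choose successively $\Psi_{i,1},\Psi_{i,2},\Psi_{i,3}$ so that $v_{i,q}=\nabla\Psi_{i,q}(x_i)$ is as far as possible from $\spn(v_{i,1},\dots,v_{i,q-1})$.
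Call this distance $\lambda_{i,q}$, so that $\lambda_{i,1}\ge\lambda_{i,2}\ge\lambda_{i,3}$.
If $\Phi\in I$, $\|\Phi\|\le L$ and $|y-x_i|\le100\rho$, then Lemma \ref{Lemma_Lists} and $\rho\ll\eta$ give
\begin{equation}\label{Eq_Upper}
\dist\big(\nabla\Phi(y),\spn(v_{i,1},\dots,v_{i,q-1})\big)\le L(\lambda_{i,q}+2\eta).
\end{equation}
In the opposite direction, for a numerical constant $c_1>0$,
\begin{equation}\label{Eq_Lower}
|t_1v_{i,1}+\dots+t_qv_{i,q}|\ge c_1\lambda_{i,q}|t|.
\end{equation}
Indeed, if $\lambda_{i,q}>0$, then in the Gram--Schmidt basis the matrix of these vectors is $\operatorname{diag}(\lambda_{i,1},\dots,\lambda_{i,q})$ times a unit triangular matrix with entries in $[-1,1]$.

If some $\lambda_{i,1}$ is less than $1/(2L_0)$, then (\ref{Eq_Upper}) with $q=1$ shows that $E$ has no $L_0$-equation.
In this case our algorithms stop and reject.
We assume from now on that this does not happen, and put $u_i=v_{i,1}/\lambda_{i,1}$.

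\begin{defin}
A vertex $i$ is \emph{flexible} if $n\le3$ and $\lambda_{i,2}>\kappa$, or if $n=4$ and $\lambda_{i,3}>\mu$.
Let $\VV$ be the set of the other vertices, and $E_0$ the set of points of $E$ within $\rho$ of some $x_i$ with $i\in\VV$.
A vertex $i\in\VV$ is \emph{rigid} if $\lambda_{i,2}\le\kappa$.
\end{defin}

\begin{prop}\label{Prop_Flexible}
If $E_0$ has an $L$-equation, then $E$ has a $C(L)$-equation.
\end{prop}
\begin{proof}
Let $q=2$ if $n\le3$ and $q=3$ if $n=4$, so that $n-q\le q-1$.
Let $i$ be flexible and $B_i=B(x_i,\rho)$.
For $z,z'\in E\cap B_i$ and $l\le q$, the equalities $\Psi_{i,l}(z)=\Psi_{i,l}(z')=0$ give $|\langle v_{i,l},z-z'\rangle|\le C\rho|z-z'|$.
By (\ref{Eq_Lower}) and $\rho\ll\mu$, the projection of $z-z'$ onto $\spn(v_{i,1},\dots,v_{i,q})$ has length at most $\frac12|z-z'|$.
Thus the projection onto the orthogonal complement, which has dimension $n-q$, is bi-Lipschitz on $E\cap B_i$.
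This gives condition (a) of Lemma \ref{Lemma_Transversality} with $k=q-1$.

Let $Z$ be the part of $E$ covered by these balls, and let $\Lambda_z\Phi=\nabla\Phi(z)$.
By (\ref{Eq_Product}) and (\ref{Eq_Lower}), the products of $\Psi_{i,1},\dots,\Psi_{i,q}$ with a bump for $B_i$ satisfy (b), and they belong to $I$.
Apply the lemma to the equation for $E_0$, with $\delta_0=1/(2n)$.
The result has gradient at least $\frac12$ on $E_0$ and at least $c(L)$ on $Z$.
Since $E=E_0\cup Z$, a constant multiple of it is an equation for $E$.
\end{proof}

Finally, suppose that $\Phi^*$ is an $L_0$-equation for $E$, and put $\nu^*_i=\nabla\Phi^*(x_i)/|\nabla\Phi^*(x_i)|$.
The bound on the second derivatives and (\ref{Eq_Upper}) give
\begin{equation}\label{Eq_Star}
\nu_i^*\approx\nu_j^*\ \text{ if }i,j\text{ are adjacent},\qquad\nu_i^*\approx\pm u_i\ \text{ if }i\text{ is rigid}.
\end{equation}

\section{Curves and surfaces}\label{Section_Three}

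For $n\le3$ every vertex of $\VV$ is rigid, so only signs remain to be chosen.

\begin{teo}[Whitney Extension for Curves and Surfaces]\label{Theorem_Three}
Let $n\in\{2,3\}$ and $m\ge2$.
Given $N\ge2$ points $E\subseteq\RR^n$ and $\tau>0$, with $CN\log N$ operations and $CN$ storage we can either certify that $\tau(E)<\tau$, or compute a function whose zero set is a $c\tau$-regular hypersurface containing $E$.
Moreover, $\FIT_\Gamma$ is solvable in polynomial time for some $\Gamma=\Gamma(m,n)$.
\end{teo}
\begin{proof}
By rescaling we can assume $\tau=1$.
After the computations of Section \ref{Section_Local}, we look for signs $s_i=\pm1$ such that
\begin{equation}\label{Eq_Signs}
|s_iu_i-s_ju_j|\le\tfrac1{100}\quad\text{for all adjacent rigid }i,j.
\end{equation}
Each such pair either makes (\ref{Eq_Signs}) impossible or prescribes $s_is_j$.
The graph has bounded degree, so a search through it settles the question in linear time.

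If $\tau(E)\ge1$, then by (\ref{Eq_Star}) the signs with $s_iu_i\approx\nu_i^*$ satisfy (\ref{Eq_Signs}).
So when there are no signs we have certified that $\tau(E)<1$.

Suppose that the signs exist.
For $x\in E_0$ choose $i\in\VV$ with $|x-x_i|\le\rho$, and put
\begin{equation}\label{Eq_RigidChoice}
\nu(x)=s_iu_i,\qquad\Phi_x=s_i\Psi_{i,1}/\lambda_{i,1}.
\end{equation}
Then $\|\Phi_x\|\le2L_0C_1$ and $\nabla\Phi_x(x)\approx\nu(x)$.
By (\ref{Eq_Signs}), Lemma \ref{Lemma_Gluing} applies with $r=\rho$ and gives a $C$-equation for $E_0$.
Propositions \ref{Prop_Flexible} and \ref{Prop_Equations}(2) turn it into the required function.
The cost is given by Lemma \ref{Lemma_Lists} and Remark \ref{Remark_Cost}.

The decision to accept or reject uses only the net and the gradients at its points.
For rational data it therefore takes polynomial time, by Lemma \ref{Lemma_Lists}.
\end{proof}

\section{Hypersurfaces in dimension four}\label{Section_Four}

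Let $n=4$.
Call $i\in\VV$ \emph{planar} if $\lambda_{i,2}\ge\kappa'$.
In this case let $N_i=\spn(v_{i,1},v_{i,2})$, and let $P_i$ be the orthogonal projection onto $N_i$.

\begin{lemma}\label{Lemma_Planes}
Let $i,j\in\VV$ with $|x_i-x_j|\le100\rho$.
\begin{enumerate}
\item If $i$ is not rigid, then $i$ and $j$ are planar.
\item If $i$ and $j$ are planar, then $P_i\approx P_j$.
\item If $i$ is planar and $E$ has an $L_0$-equation, then $P_i\nu_i^*\approx\nu_i^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply (\ref{Eq_Upper}) at the vertex $j$ to $\Psi_{i,1}$ and $\Psi_{i,2}$, with $y=x_i$.
For $q=2$ it puts $v_{i,1}$ and $v_{i,2}$ within $C_1(\lambda_{j,2}+2\eta)$ of a line.
Then (\ref{Eq_Lower}) gives $c_1\lambda_{i,2}\le2C_1(\lambda_{j,2}+2\eta)$, which proves (1).
For $q=3$ it puts these vectors within $3C_1\mu$ of $N_j$.
By (\ref{Eq_Lower}) the unit vectors of $N_i$ are combinations of them with coefficients at most $1/(c_1\kappa')$, which proves (2).
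Item (3) is (\ref{Eq_Upper}) with $q=3$.
\end{proof}

An \emph{edge} is a pair of adjacent vertices of $\VV$, and a \emph{triangle} is a triple of pairwise adjacent ones.
These are called rigid, or planar, if all their vertices are.

Orient each $N_i$, and let $J_i$ be $P_i$ followed by the positive quarter turn of $N_i$.
Then $R_i(\theta)=\cos(\pi\theta)P_i+\sin(\pi\theta)J_i$ rotates $N_i$ by $\theta$ half turns.
For a planar edge there is a unique $o_{ij}=\pm1$ with $J_j\approx o_{ij}J_i$.
Hence $R_j(\theta)\approx R_i(o_{ij}\theta)$ for every $\theta$, and $o_{ij}o_{jl}=o_{il}$ on planar triangles.

For each planar edge compute a rational $a_{ij}\in[-1,1]$ with
\[
R_i(a_{ij})u_i\approx u_j,\qquad a_{ji}=-o_{ij}a_{ij}.
\]
On a planar triangle, $a_{ij}+o_{ij}a_{jl}-a_{il}\approx e_{ijl}$ for an even integer $e_{ijl}$.

Our unknowns are integers $k_i$ for $i\in\VV$, and integers $z_{ij}=-o_{ij}z_{ji}$ for the planar edges.
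We write $s_i=(-1)^{k_i}$ and $\theta_{ij}=a_{ij}+z_{ij}$, and we denote by $[a]$ an integer nearest to $a$.
The system is:
\begin{enumerate}
\item[(S1)] the signs satisfy (\ref{Eq_Signs});
\item[(S2)] $z_{ij}\equiv k_i+k_j\pmod2$ on planar edges;
\item[(S3)] $z_{ij}=-[a_{ij}]$ on edges that are both planar and rigid;
\item[(S4)] $z_{ij}+o_{ij}z_{jl}-z_{il}=-e_{ijl}$ on planar triangles.
\end{enumerate}
Condition (S2) says that $R_i(\theta_{ij})s_iu_i\approx s_ju_j$.
Conditions (S1) and (S3) give $\pi|\theta_{ij}|\le\frac1{50}$ on the edges in (S3).
Condition (S4) says that $\theta_{ij}+o_{ij}\theta_{jl}\approx\theta_{il}$.

\begin{lemma}\label{Lemma_Necessary}
If $\tau(E)\ge1$, the system has an integer solution with all $|z_{ij}|\le3$.
\end{lemma}
\begin{proof}
For rigid $i$ choose $k_i$ with $s_iu_i\approx\nu_i^*$, and put $\varphi_i=0$.
For the other $i\in\VV$ put $k_i=0$, and use Lemma \ref{Lemma_Planes} to choose $\varphi_i\in[-1,1]$ with $R_i(\varphi_i)u_i\approx\nu_i^*$.
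Then (S1) follows from (\ref{Eq_Star}).

On a planar edge, (\ref{Eq_Star}) gives $R_i(\varphi_i-o_{ij}\varphi_j)s_iu_i\approx s_ju_j$.
So $\varphi_i-o_{ij}\varphi_j-a_{ij}\approx z_{ij}$ for an integer $z_{ij}$ with the parity required by (S2) and with $|z_{ij}|\le3$.
From $\theta_{ij}\approx\varphi_i-o_{ij}\varphi_j$ we obtain (S3) and (S4).
\end{proof}

We cannot look for bounded integer solutions directly, since this is NP-hard for general systems.
Instead we test separately for an integer solution and for a bounded real one.
The two can be combined because the relevant part of $E$ lies on a surface.
A similar use of surfaces in linear programming appears in \cite{DHK}.

Let $A$ be the set of points of $E_0$ within $3\rho$ of some $x_i$ such that $i\in\VV$ is not rigid.

\begin{prop}\label{Prop_Surface}
There are a finite simplicial complex $\TT$ of dimension at most two, and for its vertices $v$ points $p_v\in\RR^4$ and $C$-Lipschitz functions $\beta_v:A\to[0,1]$ with sum $1$, such that:
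\begin{enumerate}
\item every edge of $\TT$ lies in at most two triangles;
\item for $x\in A$, the vertices with $\beta_v(x)>0$ span a simplex and satisfy $|x-p_v|\le\rho/10$;
\item for every simplex there is a point of $A$ within $\rho/10$ of all its points $p_v$.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{Appendix_A}.
We also need a standard consequence of the integrality of network flows.

\begin{lemma}\label{Lemma_Rounding}
Let $D$ be a matrix with entries in $\{0,\pm1\}$ and at most two nonzero entries in each column.
If $w$ is real and $Dw=0$, there is a vector $w'$ of even integers with $Dw'=0$ and $|w'-w|_\infty\le4$.
\end{lemma}
\begin{proof}
Build a network with two nodes $(a,+)$ and $(a,-)$ for each row $a$, and one extra node.
A column $e$ with entries $\sigma,\sigma'$ in rows $a,b$ gives two arcs, one from $(b,-\sigma')$ to $(a,\sigma)$ and one from $(a,-\sigma)$ to $(b,\sigma')$.
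The extra node replaces the endpoints that correspond to missing entries.

Give both arcs the flow $w_e/4$.
The net inflow at $(a,\pm)$ is $\pm(Dw)_a/4=0$, so this is a circulation.
There is an integer circulation that differs from it by at most $1$ on every arc \cite{Sch}.
Let $w'_e$ be twice the sum of its values on the two arcs of $e$.
Then $(Dw')_a$ is twice the difference of the net inflows at $(a,+)$ and $(a,-)$, which is zero.
\end{proof}\begin{teo}[Fitting in Dimension Four]\label{Theorem_Four}
For $n=4$ and $m\ge2$ there is $\Gamma=\Gamma(m)$ such that $\FIT_\Gamma$ is solvable in polynomial time.
\end{teo}
\begin{proof}
After the computations of Section \ref{Section_Local}, we accept if and only if
\begin{enumerate}
\item[(i)] (S1)--(S4) have an integer solution $(k,z)$, and
\item[(ii)] the linear equations (S3) and (S4) have a real solution $y$ with $|y|_\infty\le3$.
\end{enumerate}
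Condition (S1) is either impossible or a set of congruences modulo $2$.
So (i) is a system of linear Diophantine equations and (ii) is a linear program, and both are decidable in polynomial time \cite{Sch}.
By Lemma \ref{Lemma_Necessary} we accept when $\tau(E)\ge1$.
Assume now (i) and (ii).
By Propositions \ref{Prop_Flexible} and \ref{Prop_Equations}(2), it suffices to find a $C$-equation for $E_0$.\smallskip

We first move the solutions to $\TT$.
For each vertex $v$ of $\TT$ choose $i(v)\in\VV$ with $|x_{i(v)}-p_v|\le1.1\rho$.
By Proposition \ref{Prop_Surface}(3) and Lemma \ref{Lemma_Planes}(1), $i(v)$ is planar, and the vertices of a simplex go to equal or adjacent vertices.
We write $u_v,s_v,R_v$ for $u_{i(v)},s_{i(v)},R_{i(v)}$, and pull back $o,a,e,k,z,y$ in the same way.
On degenerate edges and triangles we use $o_{ii}=1$, $a_{ii}=z_{ii}=y_{ii}=0$ and $e=0$.
An edge $vv'$ of $\TT$ is rigid if $i(v)$ and $i(v')$ are.
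Then $z$ satisfies (S2)--(S4) on $\TT$, and $y$ satisfies (S3) and (S4).

The difference $w=y-z$ vanishes on the rigid edges and satisfies one homogeneous equation for each triangle of $\TT$.
Each edge occurs in at most two of these equations, with coefficient $\pm1$.
Apply Lemma \ref{Lemma_Rounding} to the non-rigid edges, and put $w'=0$ on the rigid ones.
Then $z'=z+w'$ satisfies (S2)--(S4) on $\TT$, and $|z'|_\infty\le7$.
Put $\theta_{vv'}=a_{vv'}+z'_{vv'}$ and $\theta_{vv}=0$.\smallskip

We now define a unit vector field $\nu$ on $E_0$.
For $x\in A$ and a vertex $v$ with $\beta_v(x)>0$, let
\[
\nu_v(x)=R_v\Big(\sum_{v'}\beta_{v'}(x)\theta_{vv'}\Big)s_vu_v.
\]
If also $\beta_{v''}(x)>0$, then (S4) gives
\[
\sum_{v'}\beta_{v'}(x)\theta_{vv'}\approx\theta_{vv''}+o_{vv''}\sum_{v'}\beta_{v'}(x)\theta_{v''v'},
\]
and so $\nu_v(x)\approx\nu_{v''}(x)$ by (S2).
Put $\nu(x)=\nu_v(x)$ for some $v$ with $\beta_v(x)\ge\frac13$.

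By (\ref{Eq_Lower}), $\nu(x)$ is a combination of $v_{i(v),1}$ and $v_{i(v),2}$ with coefficients at most $1/(c_1\kappa')$.
Let $\Phi_x$ be the same combination of $\Psi_{i(v),1}$ and $\Psi_{i(v),2}$.
Since $\rho\ll\kappa'$, we have $\nabla\Phi_x(x)\approx\nu(x)$.
For $x\in E_0\setminus A$, every $i\in\VV$ with $|x-x_i|\le3\rho$ is rigid, and we define $\nu(x)$ and $\Phi_x$ by (\ref{Eq_RigidChoice}).\smallskip

It remains to check that $|\nu(x)-\nu(x')|\le\frac14$ when $|x-x'|\le r$, for a small constant $r\le\rho/10$.
If $x,x'\in A$ and $v$ is the vertex used at $x$, then $\beta_v(x')>0$.
Since the $\beta_{v'}$ are Lipschitz and $|\theta_{vv'}|\le8$, we get $\nu(x)\approx\nu_v(x')\approx\nu(x')$.
If $x,x'\notin A$ we use (S1).
Finally, let $x\in A$ and $x'\notin A$.
Every $v'$ with $\beta_{v'}(x)>0$ has $|x_{i(v')}-x'|\le3\rho$, so $i(v')$ is rigid.
By (S3) we get $|\nu(x)-s_vu_v|\le\frac1{50}$, and by (S1) we get $|s_vu_v-\nu(x')|\le\frac1{100}$.

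Lemma \ref{Lemma_Gluing} now gives a $C$-equation for $E_0$.
\end{proof}

\section{Higher dimensions}\label{Section_Hard}

\subsection{Bounded integer solutions}
A \emph{system} consists of sets $S_1,\dots,S_R\subseteq\{1,\dots,p\}$ and numbers $b_1,\dots,b_R\in\{0,1\}$.
We call it \emph{good} if the equations $\sum_{a\in S_e}z_a=b_e$ have a solution in $\{0,\pm1\}^p$ with at most two nonzero terms in each equation.
We call it \emph{$K$-bad} if the equations $\sum_{a\in S_e}z_a=2b_e$ have no integer solution with $|z|_\infty\le K$.

An instance of Label Cover is a bipartite graph together with a map $\pi_{uv}:\Sigma\to\Sigma$ for each edge $uv$.
A labelling $\ell$ of the vertices satisfies $uv$ if $\pi_{uv}(\ell(u))=\ell(v)$.
By the PCP theorem and parallel repetition \cite{ALMSS,Raz}, for every $\delta>0$ there is a finite $\Sigma$ for which it is NP-hard to distinguish the instances where some labelling satisfies all edges from those where none satisfies more than a fraction $\delta$.
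The use of a Hadamard matrix in the next proof comes from \cite{ABSS}.

\begin{prop}\label{Prop_Systems}
For every $K\ge2$ it is NP-hard to distinguish good systems from $K$-bad ones.
\end{prop}
\begin{proof}
Take $\delta<K^{-4}$.
Let $(W_{wa})$ consist of $|\Sigma|$ columns of a Hadamard matrix.
We use unknowns $y_{v,a}$, $\bar y_{v,a}$ and $h_{v,w}$, for all vertices $v$, labels $a$ and rows $w$, and the equations
\begin{gather*}
y_{v,a}+\bar y_{v,a}=0,\qquad\sum_ay_{v,a}=1,\qquad\bar y_{v,b}+\sum_{\pi_{uv}(a)=b}y_{u,a}=0,\\
h_{v,w}+\sum_{W_{wa}=1}y_{v,a}+\sum_{W_{wa}=-1}\bar y_{v,a}=0.
\end{gather*}
If a labelling satisfies all edges, its indicator vectors $y_v$ show that the system is good.

Conversely, suppose that the equations with doubled right sides have an integer solution bounded by $K$.
Since the columns of $W$ are orthogonal, $\sum_ay_{v,a}^2\le K^2$.
So the support of each $y_v$ is nonempty and has at most $K^2$ labels.
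For every edge $uv$, each $b$ in the support of $y_v$ is the image of a label in the support of $y_u$.
Choosing labels at random from the supports satisfies an expected fraction at least $K^{-4}>\delta$ of the edges.
\end{proof}

\subsection{Encoding a system in a finite set}
Let $n\ge5$, and write the points of $\RR^n$ as $(x,y)$ with $x\in\RR^{n-2}$ and $y\in\RR^2$.
To a system we associate the union $X\subseteq\RR^3\times\{0\}\subseteq\RR^{n-2}$ of the following rectangles, divided into unit squares:
\begin{itemize}
\item a \emph{strip} $[0,2R]\times\{0\}\times[2a,2a+1]$ for each unknown $a$;
\item a \emph{column} $\{2e\}\times[1,2]\times[0,2p+2]$ for each equation $e$;
\item a \emph{connector} $\{2e\}\times[0,1]\times[2a,2a+1]$ whenever $a\in S_e$.
\end{itemize}
We regard the third coordinate as vertical and orient vertical edges upwards.
The vertical edges of strips and connectors are the \emph{rungs}.
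The \emph{prescribed} edges are the horizontal edges of strips and connectors, together with the boundary edges of columns that are not rungs.
Every vertex of $X$ lies on a prescribed edge.
When $b_e=1$, the prescribed edge $\{2e\}\times\{2\}\times[0,1]$ is called \emph{turning}.

Consider integer $1$-cocycles on $X$ that equal $d$ on the turning edges and $0$ on the other prescribed edges.
Such a cocycle has a common value $z_a$ on all rungs belonging to the unknown $a$.
Summing around the boundary of a column gives
\begin{equation}\label{Eq_Column}
\sum_{a\in S_e}z_a=d\,b_e.
\end{equation}
Conversely, a good system yields such a cocycle with $d=1$ and values in $[-3,3]$.
Indeed, the values on the inner horizontal edges of a column are, up to sign, partial sums of its equation minus $b_e$.

Fix two $C^m$ piecewise polynomial maps with rational coefficients and breakpoints.
The first, $H:\RR\to\RR$, is nondecreasing, vanishes on $[-\frac14,\frac14]$ and satisfies $H(t+1)=H(t)+1$.
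The second, $\omega:\RR\to\RR^2$, has period $1$, winds once around the origin in each period, and satisfies $\omega(0)=(1,0)$ and $\frac12\le|\omega|\le2$.
Define $\nu_0(x)=\omega(H(x_3))$ on turning edges, and $\nu_0(x)=(1,0)$ on the other prescribed edges.

For $h\le\frac18$ the inverse of an integer, let $E_h$ consist of the points
\begin{align*}
&(x,0),&&x\in h\ZZ^{n-2}\text{ within distance }h\text{ of }X,\\
&(x,h\nu_0(x)^\perp),&&x\in h\ZZ^{n-2}\text{ on a prescribed edge},
\end{align*}
where $\perp$ denotes a quarter turn.
For fixed $h$, the set $E_h$ is rational and computable in polynomial time.

\begin{lemma}\label{Lemma_Good}
There is $\tau_1>0$, depending only on $m$ and $n$, such that $\tau(E_h)\ge\tau_1$ for every good system and every $h$.
\end{lemma}
\begin{proof}
Take the cocycle with $d=1$ described above.
On each unit square $Q$ of $X$, let $f_Q$ be a bilinear function with integer values at the vertices whose increments along the edges are the values of the cocycle.
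Where two squares meet, their functions differ by an integer constant.

Applied to each coordinate, $H$ maps the $\frac14$-neighbourhood of $Q$ into $Q$.
So the formulas $\nu(x)=\omega(f_Q(H(x)))$ agree on overlaps and define a $C^m$ map on the $\frac14$-neighbourhood of $X$.
Its derivatives are bounded by $C$, we have $|\nu|\ge\frac12$, and $\nu=\nu_0$ on the prescribed edges.

Let $\chi(x,y)$ be a cutoff of norm at most $C$ that equals $1$ when $\dist(x,X)\le\frac18$ and $|y|\le1$, and vanishes when $\dist(x,X)\ge\frac15$ or $|y|\ge2$.
Then $2\chi(x,y)\langle\nu(x),y\rangle$ is a $C$-equation for $E_h$, and Proposition \ref{Prop_Equations}(2) applies.
\end{proof}

\begin{lemma}\label{Lemma_Bad}
For every $\tau_0>0$ there are $h$ and $K$ such that $\tau(E_h)<\tau_0$ for every $K$-bad system.
\end{lemma}
\begin{proof}
Let $L=C(\tau_0)$ be as in Proposition \ref{Prop_Equations}(1), and choose $h$ with $Lh$ small.
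Suppose that $\tau(E_h)\ge\tau_0$.
Let $\Phi$ be an $L$-equation for $E_h$, and put $g(x)=\nabla_y\Phi(x,0)$, a $CL$-Lipschitz map.

At a point $x\in X\cap h\ZZ^{n-2}$, the function $\Phi(\cdot,0)$ vanishes at $x$ and at its grid neighbours, so $|\nabla_x\Phi(x,0)|\le CLh$.
Hence $|g|\ge\frac12$ on all of $X$.
In the same way $|\langle g,\nu_0^\perp\rangle|\le CLh$ on the prescribed edges.
So on these edges the lines spanned by $g$ and $\nu_0$ form an angle less than $\pi/10$.
In particular, at every vertex of $X$ the argument of $g$ is within $\pi/10$ of $\pi\ZZ$.

Along each edge lift the argument of $g$, round its two end values to multiples of $\pi$, and divide their difference by $\pi$.
This defines an integer cochain bounded by some $K=CL$.
It is a cocycle because $g$ does not vanish on the squares.
It equals $2$ on the turning edges and $0$ on the other prescribed edges.
By (\ref{Eq_Column}) the system is not $K$-bad.
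\end{proof}

\begin{teo}[Hardness of Fitting]\label{Theorem_Hard}
For all $n\ge5$, $m\ge2$ and $\Gamma\ge1$, the problem $\FIT_\Gamma$ is NP-hard.
\end{teo}
\begin{proof}
Take $\tau_1$ rational as in Lemma \ref{Lemma_Good}.
Take $h$ and $K$ as in Lemma \ref{Lemma_Bad}, for $\tau_0=\tau_1/\Gamma$.
The set $E_h/\tau_1$ must be accepted for good systems and rejected for $K$-bad ones.
Proposition \ref{Prop_Systems} concludes the proof.
\end{proof}

\subsection{Undecidability}
We use the following theorem of \v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'inek and Wagner \cite{CKMVW}.
No algorithm decides, given finite simplicial complexes $A\subseteq X$ with $\dim X=4$ and a simplicial map $f$ from $A$ to a fixed triangulation of $S^2$, whether $f$ extends continuously to $X$.
The link between hypersurfaces and this problem is the condition on tangent planes studied in \cite{ON}.

\begin{teo}\label{Theorem_Undecidable}
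For $n\ge12$ and $m\ge2$, no algorithm decides whether a compact semialgebraic set $E\subseteq\RR^n$, defined over $\QQ$, lies on a $C^m$ hypersurface.
\end{teo}
\begin{proof}
We reduce the extension problem to this one.
We may assume that $A$ is nonempty and connected.
Otherwise we add to both $A$ and $X$ a new vertex, joined by new paths to the components of $A$, and we map these paths to edge paths. This does not change the answer.

Realize $S^2$ as a polyhedral sphere around the origin of $\RR^3$.
Embed $X$ in $\RR^{n-3}$ with rational vertices, which is possible because $n-3\ge9$.
Compute a compact rational polyhedral regular neighbourhood $U$ of $X$; it retracts onto $X$ and is the closure of its interior.
By enumeration and Tarski's algorithm, find a rational polynomial map $F:\RR^{n-3}\to\RR^3$ with $|F-f|<|f|$ on $A$.
Let
\[
E=(U\times\{0\})\cup\{(x,y)\in A\times\RR^3\mid |y|\le1,\ \langle F(x),y\rangle=0\}.
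\]

Suppose that a hypersurface contains $E$, and let $\nu$ be a continuous unit normal to it.
On $U\times\{0\}$ the vector $\nu$ lies in $\{0\}\times\RR^3$.
On $A\times\{0\}$ it equals $\pm F/|F|$, with a constant sign because $A$ is connected.
By the homotopy extension property, $f$ extends to $X$.

Conversely, suppose that $f$ extends to $X$.
Then $F|_A$ extends to a continuous map $U\to\RR^3\setminus\{0\}$.
Approximate this map by a smooth one, and blend the approximation with $F$ by a cutoff supported close to $A$.
We obtain a smooth map $G:\RR^{n-3}\to\RR^3$ that equals $F$ on $A$ and has no zeros on $U$.
The product of $\langle G(x),y\rangle$ with a cutoff and a large constant is an equation for $E$.
By Proposition \ref{Prop_Equations}(2), $E$ lies on a hypersurface.
\end{proof}

\section{Open questions}\label{Section_Open}

We have located the dimension at which the constant-factor approximation of $\tau(E)$ passes from polynomial time to NP-hardness.
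Three questions remain.

The first concerns dimension four.
Our algorithm only estimates $\tau(E)$, because the complex $\TT$ is used in the proof of correctness and is not computed.
Can one produce the hypersurface in nearly linear time, as in lower dimensions?

The second concerns $d$-dimensional manifolds in $\RR^n$ with $d<n-1$, which we have not treated.
Their normal bundles need not be trivial, so the equations of Section \ref{Section_Equations} have to be replaced by sections of vector bundles.
For which pairs $(d,n)$ is there a polynomial-time approximation?

The third is to find the least dimension in which Theorem \ref{Theorem_Undecidable} holds.
We have made no attempt to optimize the value $12$.

\appendix
\section{Proof of Proposition \ref{Prop_Surface}}\label{Appendix_A}

In this appendix regularity is meant with $m=2$.
We use the standard triangulation theorem for manifolds of bounded geometry, in the following form.
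For all $r,h>0$ there is $K$ such that every compact $r$-regular surface without boundary in $\RR^5$ has a triangulation whose triangles have diameter at most $h$ and whose barycentric coordinates are $K$-Lipschitz.
The construction goes back to Whitney \cite[Chapter IV]{W57}.
Bounds that depend only on curvature and injectivity radius are given in \cite{BDG}, and they apply after a $C^2$-small smoothing of the surface.

The surface below is the zero set of a projected vector field, a device also used in \cite{FMN}.

\begin{proof}[Proof of Proposition \ref{Prop_Surface}]
We may assume that $A\ne\emptyset$.
Let $j$ range over the vertices of $\VV$ with $\dist(x_j,A)\le\rho$.
By Lemma \ref{Lemma_Planes} they are all planar.
Let $(w_{j,1},w_{j,2})$ be the basis of $N_j$ dual to $(v_{j,1},v_{j,2})$, and put
\[
V_j=\Psi_{j,1}w_{j,1}+\Psi_{j,2}w_{j,2}:\RR^4\to N_j.
\]
Then $V_j=0$ on $E$ and $DV_j(x_j)=P_j$.
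Moreover $\|V_j\|\le C/\kappa'$ with $C$ depending only on $m$, so $DV_j\approx P_j$ on $B(x_j,2\rho)$.

Take a partition of unity $(\zeta_j)$ on the $\rho/2$-neighbourhood of $A$, subordinate to the balls $B(x_j,2\rho)$ and with derivatives bounded by $C$.
Let $V=\sum_j\zeta_jV_j$.
The symmetric matrix $\sum_j\zeta_j(y)P_j$ is close to a projection of rank two, by Lemma \ref{Lemma_Planes}(2).
Let $P(y)$ be its spectral projection for the two largest eigenvalues.
The map $P$ has derivatives up to order two bounded by $C$.

For $x\in A$ we have $V(x)=0$, and $DV(x)\approx P(x)$ by (\ref{Eq_Product}).
For $y$ near $x$, the equation $P(y)V(y)=0$ is equivalent to $P(x)P(y)V(y)=0$.
The derivative at $x$ of the latter left side is $P(x)DV(x)\approx P(x)$.
By the implicit function theorem there is a constant $r_1>0$ such that, in each ball $B(x,2r_1)$ with $x\in A$, the set $\{PV=0\}$ is a two-dimensional graph of bounded $C^2$ norm.
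Hence
\[
S=\{y\mid\dist(y,A)<r_1,\ P(y)V(y)=0\}
\]
is a $C^2$ surface containing $A$.

We next close $S$ up.
Take a function $g$ of norm at most $C$, equal to $1$ within $r_1/4$ of $A$ and to $-1$ at distance at least $r_1/2$.
Let $Z$ be the set of $y\in S$ with $r_1/4\le\dist(y,A)\le r_1/2$, and cover it by balls of a small constant radius centred on a net of $Z$.
Apply Lemma \ref{Lemma_Transversality} with $k=2$, $\delta_0=\frac12$ and $\Lambda_yg=(g(y),\nabla_Sg(y))$, where $\nabla_S$ is the tangential gradient.
As perturbations use a bump multiplied by $1$ and by two linear coordinates of the tangent plane at the centre.

After this change, $|g|+|\nabla_Sg|\ge c$ on $S$.
We still have $g=1$ within $r_1/8$ of $A$, and $g\le-\frac12$ at distance at least $r_1/2$.
Therefore
\[
\widetilde S=\{(y,t)\in S\times\RR\mid t^2=g(y)\}
\]
is a compact $c$-regular surface without boundary in $\RR^5$, and it contains $A\times\{1\}$.

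Triangulate $\widetilde S$ with $h=\rho/10$, and let $\TT$ consist of the triangles that meet $A\times\{1\}$, with their faces.
Let $p_v$ be the projection of the vertex $v$ to $\RR^4$, and let $\beta_v(x)$ be the barycentric coordinate of $(x,1)$ at $v$.
Property (1) holds because $\widetilde S$ is a surface.
Properties (2) and (3) follow from the bound on the diameters.
\end{proof}

\end{document}
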